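\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}

\title{Non self-similar singularities of mean curvature flow\\
modelled on arbitrary regular area-minimizing cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which minimal cones occur as tangent flows at the first singular time of a mean curvature flow.
Examples are known for quadratic cones, and for strictly stable minimizing cones under additional conditions.
We prove that every area-minimizing hypercone with an isolated singularity occurs, with multiplicity one,
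for a flow of closed embedded hypersurfaces.
No symmetry, strict stability or strict minimality is assumed.
Either Hardt--Simon leaf can be prescribed as the type II limit, with infinitely many blow-up rates.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We consider closed embedded hypersurfaces $M_t\subset\R^{n+1}$ moving by mean curvature:
\begin{equation}\label{MCF}
 (\pa_tx)^\perp=\vec H,\qquad x\in M_t,\quad -\tau\le t<0.
\end{equation}
Every such flow ends at a finite time, at which the second fundamental form $A$ becomes unbounded.
We take this time to be $0$ and place a singular point at the origin.
By Huisken's monotonicity formula, subsequential limits of $M_t/\sqrt{-t}$ are weak self-shrinkers
(\cite{Huisken}, \cite{Ilmanen}).
The flows they generate are called tangent flows.
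A basic problem is to decide which shrinkers arise in this way.
Closed smooth shrinkers obviously do,
and Lee and Zhao \cite{LZ} realized the smooth asymptotically conical ones.

The simplest singular shrinkers are the minimal cones.
If a nonflat cone is a tangent flow, then the type I bound $\max|A|\le c/\sqrt{-t}$ fails,
and the flow has a second, much smaller length scale.
Vel\'azquez \cite{V} constructed the first examples, for the Simons cones.
They were studied further by Guo and Sesum \cite{GS},
and Stolarski \cite{S1} proved that some of them have bounded mean curvature.
Liu \cite{Liu} obtained closed examples for quadratic cones.
Huang \cite{Huang} removed the symmetry assumption
for minimizing cones which are strictly stable and satisfy further technical conditions.
In the converse direction, a bound on the mean curvature forces the tangent flow to be a minimal cone \cite{S2},
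and uniqueness of such tangent flows is studied in \cite{FH}.
These works leave open whether every regular area-minimizing hypercone is a tangent flow of a smooth flow.
Here regular means smooth away from the vertex.
We show that the answer is yes.

Let $\C\subset\R^{n+1}$ be such a cone, not a hyperplane.
Its positive homogeneous Jacobi fields have degrees $-\gamma^-$ and $-\gamma^+$,
where $0<\gamma^-\le\gamma^+$ and $\gamma^-+\gamma^+=n-2$.
By Hardt and Simon \cite{HS}, each side of $\C$ is foliated by the dilates of a smooth minimal hypersurface $S$.
This leaf approaches $\C$ like $|x|^{-\beta}$, possibly with a logarithmic factor,
where $\beta\in\{\gamma^-,\gamma^+\}$ (see Lemma \ref{HS-lem}).
We put
\begin{equation}\label{alpha}
 \alpha=
 \begin{cases}
 1+\beta & \text{if } 2\beta<n\quad\text{(Case I)},\\
 3+\gamma^- & \text{if } 2\beta\ge n\quad\text{(Case II)}.
 \end{cases}
\end{equation}

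\begin{thm}\label{1-thm}
Let $\C\subset\R^{n+1}$ be any nonflat regular area-minimizing hypercone,
let $S$ be the Hardt--Simon leaf on either side of it, and let $\ell>\alpha/2$ be an integer.
Then there are a solution of \eqref{MCF} consisting of smooth closed connected embedded hypersurfaces
and a function $\lambda(t)=(-t)^{\ell/\alpha+o(1)}$ with the following properties as $t\to0$.
\begin{enumerate}
\item[\rm(i)] $|A|\le c/|x|$ on $M_t$, and the origin is the only singular point at time $0$.
\item[\rm(ii)] $M_t/\sqrt{-t}\to\C$ with multiplicity one, as varifolds and locally smoothly away from the origin.
\item[\rm(iii)] $M_t/\lambda(t)\to S$ locally smoothly, and $c^{-1}\le\lambda(t)\max_{M_t}|A|\le c$.
\end{enumerate}
\end{thm}

If $\C$ is strictly stable and strictly minimizing, then $\beta=\gamma^-<(n-2)/2$ (Theorem 3.2 in \cite{HS}).
In this situation we obtain more.

\begin{thm}\label{2-thm}
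If $\beta<(n-2)/2$, then $\lambda(t)/(-t)^{\ell/\alpha}$ has a finite positive limit
for the flow constructed in Theorem {\rm\ref{1-thm}}.
If in addition $\ell>\alpha$, then its mean curvature is bounded on $[-\tau,0)$.
\end{thm}

\begin{rem}
For the Simons cone in $\R^8$ we have $\alpha=3$, and the exponents $\ell/3$, $\ell\ge2$, are those of \cite{V}.
To our knowledge it is not known whether regular minimizing hypercones are always strictly stable or strictly minimizing,
so an unconditional theorem has to cover every possible value of $\beta$.
Cones with non isolated singularities are not treated here.
\end{rem}

The proof uses the matching scheme of Herrero and Vel\'azquez \cite{HV},
in the non radial form which Harada \cite{Harada} developed for the heat equation with a nonlinear boundary condition.
The cone plays the role of the singular stationary solution, and the leaves play the role of the regular ones.
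We take three ideas from \cite{Harada}.
The linearized equation is divided by a positive homogeneous solution $\sigma$, which removes the singular potential.
The inner region is controlled by comparison with the ordered family of stationary solutions, as also in \cite{V}.
The low modes are required to vanish at a final time, and a degree argument provides such solutions.

That scheme rests on a strict Hardy inequality and on the slow decay of the regular solutions.
We have neither.
Instead we construct barriers which determine the matching law in every case.
Write the height of $M_t$ over $\C$ as $\sigma w$.
Up to constants and logarithms, the law is
\[
 \lambda^\alpha=w(0,t)\quad\text{in Case I},\qquad
 \frac{d}{dt}\lambda^\alpha=w(0,t)\quad\text{in Case II}.
\]
The second law is of the kind found for the energy critical heat equation (\cite{FHV}, \cite{dPMW}).
It creates one more unstable direction, and it requires a proof that the tip of $M_t$ follows a single leaf.
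For this we double the variables.
That device, and our treatment of the boundary condition at the vertex, come from the theory of viscosity solutions \cite{CIL}.
The a priori estimates are then closed by a compactness argument, in the spirit of the blow-up arguments in \cite{S1}.
Such an argument does not see logarithmic corrections.

Sections \ref{Not-sec} and \ref{Pre-sec} fix notation and describe the stationary solutions.
Section \ref{Lin-sec} treats the linearized equation on the cone.
In Section \ref{Fun-sec} we reduce Theorem \ref{1-thm} to a priori estimates,
which are proved in Sections \ref{Ext-sec}--\ref{Long-sec}.
Section \ref{H-sec} proves Theorem \ref{2-thm}.
The Appendix solves an elliptic equation on $S$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notations}\label{Not-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $r=|x|$ and $B_s=\{r\le s\}$.
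From now on the vertex is removed from $\C$.
The letter $c$ denotes positive constants.
The notation $f=O_*(r^s)$ means that $|\nabla^kf|\le c_kr^{s-k}$ for all $k\ge0$ and large $r$.
We fix a smooth cut off function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

For a hypersurface $X$ with unit normal $\nu$ we put $H=\vec H\cdot\nu$ and $L_X=\Delta_X+|A|^2$.
All reference hypersurfaces $X$ below satisfy $|\nabla^kA|\le c_kr^{-1-k}$
and have a tubular neighborhood of width comparable to $r$.
The graph of $u$ over $X$ is $\{x+u(x)\nu(x)\}$, and $u$ is called its height.
Put
\[
 [u]=r^{-1}|u|+|\nabla u|+r|\nabla^2u|.
\]
If $X$ is minimal and $[u]$ is small, the graph has mean curvature $L_Xu+O(r^{-1}[u]^2)$.
It solves \eqref{MCF} if and only if
\begin{equation}\label{graph}
 u_t=\mathcal M(x,u,\nabla u,\nabla^2u)=L_Xu+O(r^{-1}[u]^2),
\end{equation}
where $\mathcal M$ is smooth with scale invariant bounds.
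Since $\mathcal M(x,0,0,0)=0$, we can also write this as
\begin{equation}\label{linear}
 u_t=a^{kl}\nabla_{kl}u+r^{-1}a^k\nabla_ku+r^{-2}a^0u,
\end{equation}
with uniformly bounded coefficients and uniformly positive $(a^{kl})$.

Each hypersurface $X$ that we compare with another is, in the region considered, a small graph over a dilate of $S$.
It has an open lower side $X^-$, which contains the origin, and $\nu$ points out of $X^-$.
We write $X\le Y$ on $B_s$ if $\overline{X^-}\cap B_s\subset\overline{Y^-}$,
and $X<Y$ on $B_s$ if $\overline{X^-}\cap B_s\subset Y^-$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{Pre-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The singular stationary solution}

The link $\Sigma=\C\cap\pa B_1$ is connected.
Let $\kappa_1<\kappa_2\le\cdots$ be the eigenvalues of $-\Delta_\Sigma-|A_\Sigma|^2$,
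with orthonormal eigenfunctions $e_j$ and $e_1>0$.
Since $\C$ is stable and not flat, $-(n-2)^2/4\le\kappa_1<0$.
We put
\[
 \gamma_j^\pm=\frac{n-2}2\pm\sqrt{\frac{(n-2)^2}4+\kappa_j},\qquad \gamma^\pm=\gamma_1^\pm .
\]
Then $L_\C(r^{-\gamma_j^\pm}e_j)=0$.

\subsection{Regular stationary solutions}

\begin{lem}[Theorem 2.1 and (1.9) in \cite{HS}]\label{HS-lem}
Each of the two components $E$ of $\R^{n+1}\setminus\overline\C$ contains a connected smooth properly embedded
minimal hypersurface $S$ with ${\rm dist}(0,S)=1$ and $J:=x\cdot\nu>0$, whose dilates foliate $E$.
Outside a compact set, $S$ is the graph over $\C$ of a function $h>0$ with
\[
 h=r^{-\beta}(c_1+c_2\log r)e_1+O_*(r^{-\beta-\delta_0}),\qquad\beta\in\{\gamma^-,\gamma^+\},\quad\delta_0>0.
\]
Here $c_2=0<c_1$, or else $\gamma^-=\gamma^+$ and $c_2>0$.
\end{lem}

The derivative bounds contained in $O_*$ follow from the Schauder estimates.
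We identify the end of $S$ with that of $\C$, and similarly for the dilates of $S$.
Then $L_SJ=0$ and $J=h-rh_r+O_*(r^{-\beta-1})=(1+\beta+o(1))h$.
We fix $\xi_0\in S$ with $|\xi_0|=1$, so that $\nu(\xi_0)=\xi_0$.

In Case II we necessarily have $\beta=\gamma^+\ge\gamma^-+2$.
We define
\[
 \gamma=\begin{cases}\beta&\text{in Case I},\\ \gamma^-&\text{in Case II},\end{cases}
 \qquad \sigma=r^{-\gamma}e_1,\qquad D=n-2\gamma>0,\qquad \Delta_D=\pa_r^2+\frac{D-1}r\pa_r .
\]
Then $L_\C(\sigma w)=\sigma\Delta_Dw$ for radial $w$.
In Case II we have $D\ge4$.
The next lemma is proved in the Appendix.

\begin{lem}\label{T-lem}
There is a smooth function $T$ on $S$ with $L_ST=J$ and $T(\xi_0)=0$ such that, as $r\to\infty$,
\[
 T=(c+o(1))r^{3-\alpha}(\log r)^\iota e_1,\qquad x\cdot\nabla T=(3-\alpha+o(1))T,\qquad r^k|\nabla^kT|\le c_kT,
\]
with $c>0$ and $\iota\in\{0,1\}$.
In Case I, $T/(r^2h)\to\alpha/(2D)$.
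In Case II, $T/(r^2h)\to\infty$.
\end{lem}

Put $h_\lambda=\lambda h(\cdot/\lambda)$ and $T_\lambda=\lambda^3T(\cdot/\lambda)$.
We can choose $c_*>0$ so that $a(\lambda)=c_*\lambda^\alpha|\log\lambda|^\iota$ satisfies
\begin{equation}\label{limits}
 \frac{(h_\lambda,T_\lambda)}{a(\lambda)}\to
 \begin{cases}
 (\sigma,\ \alpha r^2\sigma/(2D))&\text{in Case I},\\
 (0,\ \alpha\sigma)&\text{in Case II},
 \end{cases}
\end{equation}
locally smoothly on $\C$ as $\lambda\to0$.

Let $\Gamma(\lambda,f)$ be the graph of $fT_\lambda$ over $\lambda S$.
For $b,Q>0$ and a polynomial $F$ in $r^2$ we write
\[
 \Gamma_b[Q,F]=\Gamma\Bigl(bQ^{1/\alpha},\frac F{\alpha Q}\Bigr),\qquad
 w[Q,F]=\begin{cases}Q+r^2F/(2D)&\text{in Case I},\\ F&\text{in Case II}.\end{cases}
\]

\begin{lem}\label{order-lem}
Let $b_i\to0$, $Q_i\to Q>0$ and $F_i\to F$, the degrees being bounded. Fix $s>0$.
\begin{enumerate}
\item[\rm(a)] The height $u_i$ of $\Gamma_{b_i}[Q_i,F_i]$ over its leaf satisfies $\sup_{B_s}[u_i]\to0$.
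At points $x_i\in\C\cap B_s$ with $|x_i|/b_i\to\infty$, its height over $\C$ is
\begin{equation}\label{height}
 \bigl(Q^{(1+\beta)/\alpha}+o(1)\bigr)h_{b_i}+\bigl(F/\alpha+o(1)\bigr)T_{b_i}.
\end{equation}
Divided by $a(b_i)$, this height converges locally smoothly on $\C$ to $\sigma w[Q,F]$.
\item[\rm(b)] Let $\tilde Q_i\to\tilde Q$, $\tilde F_i\to\tilde F$ be a second such sequence.
If $Q<\tilde Q$ and $w[Q,F]<w[\tilde Q,\tilde F]$ for $0\le r\le s$,
then $\Gamma_{b_i}[Q_i,F_i]<\Gamma_{b_i}[\tilde Q_i,\tilde F_i]$ on $B_s$ for large $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{T-lem} gives $[u_i]\le c(b_i^2+b_i^\alpha)|\log b_i|$ on $B_s$.
Where $r/b_i\to\infty$, the normal of the leaf is $o(1)$-close to that of $\C$.
Moving by $u_i$ along it changes the height over $\C$ by $(1+o(1))u_i$ and the foot point by $o(r)$.
So \eqref{height} follows from the asymptotics of $h$ and $T$.
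The last claim of (a) follows from \eqref{limits}.

Suppose that (b) fails at points $x_i$ along a subsequence.
After division by $b_i$, the two hypersurfaces converge to the strictly ordered leaves $Q^{1/\alpha}S$ and $\tilde Q^{1/\alpha}S$.
Hence $|x_i|/b_i\to\infty$, and we can use \eqref{height}.
In Case I this expression equals $(w[Q,F]+o(1))h_{b_i}$, so the heights are strictly ordered.
In Case II both coefficients in \eqref{height} are strictly ordered, and $h_{b_i},T_{b_i}>0$.
Either way we have a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linearized problem around the cone}\label{Lin-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Eigenfunctions}

For $m>0$ and $k\ge0$, let $W^m_k$ be the polynomial in $(r^2,t)$
with $\pa_tW_k^m=\Delta_mW_k^m$ and $W_k^m(0,t)=(-t)^k$.
At $t=-1$ it is a multiple of the Laguerre polynomial $L_k^{(m/2-1)}(r^2/4)$.
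Put $g_1=\gamma$, $g_j=\gamma_j^-$ for $j\ge2$, and
\[
 U_{jk}=r^{-g_j}e_jW_k^{n-2g_j},\qquad\phi_{jk}=U_{jk}(\cdot,-1),\qquad p_{jk}=2k-g_j .
\]
Then $U_{jk}$ solves $U_t=L_\C U$ and is parabolically homogeneous of degree $p_{jk}$.
By the completeness of the Laguerre polynomials,
the $\phi_{jk}$ form an orthogonal basis of $L^2_\rho(\C)$, where $\rho=e^{-r^2/4}$.
The functions
\[
 \Theta_{jk}(x,t)=\|\phi_{jk}\|_\rho^{-2}\,|t|^{-(n+p_{jk})/2}(\phi_{jk}\rho)\bigl(x/\sqrt{|t|}\bigr)
\]
solve $\Theta_t+L_\C\Theta=0$.
At any fixed $t<0$, the coefficient of $U_{jk}$ in the expansion of a function $V$ is $\int_\C V\Theta_{jk}$.

The singularity will be driven by the mode $U_*=\sigma W$, where
\[
 W=W_\ell^D\quad\text{in Case I},\qquad W=\pa_tW_\ell^D=-\ell\,W_{\ell-1}^D\quad\text{in Case II}.
\]
We let $*$ stand for the index $(1,\ell)$ or $(1,\ell-1)$ respectively,
and we renormalize that basis element to be $U_*$.
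In both cases its degree is
\[
 p=2\ell+1-\alpha>1 .
\]
We have $\phi_*=\sigma w[1,F_*]$ for a polynomial $F_*$ of degree $\ell-1$ in $r^2$ with $F_*(0)=-\ell$.
The set
\[
 \Pi=\{(j,k)\ne*;\ p_{jk}\le p\}
\]
is finite.
It may contain resonant indices, that is, indices with $p_{jk}=p$.
These have $j\ge2$.

\subsection{Heat kernel and representation formula}

For every $D>0$ the operator $\Delta_D$ has the positive heat kernel
\[
 (2t)^{-1}(rs)^{1-D/2}e^{-(r^2+s^2)/4t}I_{D/2-1}(rs/2t)
\]
with respect to $s^{D-1}ds$ (Chapter XI in \cite{RY}).
It has mass one and is smooth in $(r^2,t)$ up to $r=0$ for $t>0$.
We denote the semigroup by $e^{t\Delta_D}$.
If $D<2$, boundedness at $r=0$ does not determine a solution, and we need the following condition.

\begin{df}
A function $w$ on $\C\times I$ \emph{has a cusp} at an interior time $t''$ of $I$
if there are a smooth function $g(t)$, a constant $c>0$ and a choice of sign such that
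\[
 \pm(w-g(t))\le-c\,r^{2-D}\qquad\text{for $(x,t)$ near }(0,t''),
\]
and $w\to g(t'')$ along some sequence tending to $(0,t'')$.
\end{df}

\begin{lem}\label{rep-lem}
Let $I\subset(-\infty,0)$ be an interval.
Let $V$ be a smooth solution of $V_t=L_\C V$ on $\C\times I$ with $|V|\le c(r^{-\gamma}+r^{p+1})$, locally uniformly in $t$.
If $D<2$, assume that $w=V/\sigma$ has no cusp.
Then every $C_{jk}=\int_\C V\Theta_{jk}$ is independent of $t$.
\end{lem}

\begin{proof}
The integrals are continuous on $I$, so we may work in its interior.
For $j\ge2$, we test the equation with $(1-\chi(r/s))\Theta_{jk}$.
The cut off produces an error $O(s^{n-2-\gamma-\gamma_j^-})$.
The exponent is at least $\gamma^--\gamma_j^->0$, so we can let $s\to0$.

For $j=1$, put $\bar w=r^\gamma\int_\Sigma Ve_1$.
It solves $\bar w_t=\Delta_D\bar w$ for $r>0$ and is bounded near $r=0$.
We first show that
\begin{equation}\label{perp}
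 w-\bar w=o(r^{2-D})\quad\text{as }r\to0,\text{ locally uniformly in }t,\qquad\text{if }D<2 .
\end{equation}
In this case $\gamma=\gamma^+$ and $2-D=\gamma-\gamma^-<2$.
Where it is positive, $Y=\|V-\sigma\bar w\|_{L^2(\Sigma)}$ satisfies
\[
 Y_t\le Y_{rr}+(n-1)r^{-1}Y_r-\kappa_2r^{-2}Y .
\]
The operator on the right maps $r^{-s}$ to a negative multiple of $r^{-s-2}$ if $\gamma_2^-<s<\gamma_2^+$.
Choose $s_1,s_2$ in this range with $\gamma-2<s_1<\gamma^-$ and $s_2>\gamma$.
Fix $t_1$.
The function $(t-t_1)Y$ is a subsolution up to the source $Y\le cr^{-\gamma}$.
The maximum principle on $\{0<r<1\}$ therefore gives $(t-t_1)Y\le cr^{-s_1}+\eta r^{-s_2}$ for every $\eta>0$.
Letting $\eta\to0$ and using interior estimates, we get $|V-\sigma\bar w|\le cr^{-s_1}$.
This proves \eqref{perp}.

Now let $D>0$ be arbitrary and fix $t_1<t_2$. Put\[
 \hat w=e^{(t-t_1)\Delta_D}\bar w(t_1),\qquad \Psi=e^{(t-t_1)\Delta_D}(r^{-D/2}+r^m),\qquad m=p+\gamma+2 .
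\]
By scaling, $\Psi\ge c(r^2+t-t_1)^{-D/4}+cr^m$.
For $0<\eta'\ll\eta$, consider on $t_1\le t<t_2$ the strict subsolution
\[
 z=\bar w-\hat w-\eta\Psi-\frac\eta{t_2-t}+\eta'\int_1^rs^{1-D}ds .
\]
It is negative at $t=t_1$.
It tends to $-\infty$ as $r\to\infty$, as $t\to t_2$, and as $(r,t)\to(0,t_1)$.
So if $\sup z>0$, a maximizing sequence converges to some $(0,t'')$ with $t_1<t''<t_2$.
For $D\ge2$ this is impossible, because the last term tends to $-\infty$.
For $D<2$, recall that $\hat w$ and $\Psi$ are smooth in $(r^2,t)$ near $(0,t'')$.
Then the inequality $z\le\sup z$ and \eqref{perp} show that $w$ has a cusp at $t''$.
Hence $z\le0$, and so $\bar w\le\hat w$.
The same argument applies to $-V$, and thus $\bar w=\hat w$.
In particular $\bar w$ is smooth in $r^2$.
Integrating by parts in $\frac d{dt}C_{1k}$ now leaves a boundary term $O(r^D)$, which vanishes at $r=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
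\section{Functional setting}\label{Fun-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We round off the corner of $\pa(E\cap B_6)$.
This gives a compact hypersurface $\hat\C$ which is smooth away from the origin and agrees with $\C$ in $B_5$.
For small $\lambda$, let $\hat S_\lambda$ be equal to $\lambda S$ in $B_1$,
and to the graph of $\chi(r/2)h_\lambda$ over $\hat\C$ elsewhere.
These hypersurfaces are closed, connected and embedded.
They satisfy the bounds of Section \ref{Not-sec} uniformly in $\lambda$.

We put $\omega=\ell/\alpha>1/2$ and choose constants in the following order.
\begin{enumerate}
\item $\eps_0>0$ is so small that Section \ref{Not-sec} applies whenever $[u]\le10\eps_0$.
\item $R>1$ is so large that $\psi=r^{p+1}+\frac12R^2t\,r^{p-1}$ is a strict supersolution of every equation
\eqref{linear} on $\C\cap\{r\ge R\sqrt{|t|}\}$.
This is possible because $\psi_t=\frac12R^2r^{p-1}$, while the spatial terms are at most $cr^{p-1}$ with $c$ independent of $R$.
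Note that $\frac12r^{p+1}\le\psi\le r^{p+1}$ on this set.
\item $K=1+\alpha^{-1}\max_{r\le2R}|F_*|$.
\item $\theta,\delta>0$ are the small constants of Lemma \ref{res-lem}.
\item $\eps>0$ is small in terms of the previous constants.
In particular $4\eps<2\omega-1$ and $2\alpha\eps<\min\{\delta,1/2\}$,
and $2\alpha\eps<|p_{jk}-p|$ whenever $p_{jk}\ne p$.
\item $\tau_0>0$ is small in terms of all the above. We always assume $0<\tau\le\tau_0$.
\end{enumerate}

The $\phi_{jk}$ are linearly independent on $\C\cap\{1/2<r<1\}$.
So for $(j,k)\in\Pi$ we can fix smooth $\zeta_{jk}$, compactly supported in this annulus,
such that $\zeta_{jk}-\phi_{jk}$ is orthogonal to all basis elements with index in $\Pi\cup\{*\}$.
The parameter $d$ consists of the numbers $d_{jk}$, $(j,k)\in\Pi$, together with one more number $d_*$ in Case II.
In Case I we put $d_*=0$.
For $|d|\le\eps$, let $M_{-\tau}$ be the graph over $\hat S_{\lambda_0}$, $\lambda_0=\tau^\omega$, of
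\begin{equation}\label{data}
 u_0=\frac{1+d_*}{\alpha\tau}F_*\Bigl(\frac r{\sqrt\tau}\Bigr)\chi\Bigl(\frac r{\tau^{1/4}}\Bigr)T_{\lambda_0}
 +\sqrt\tau\,a\Bigl(\frac{\lambda_0}{\sqrt\tau}\Bigr)\sum_{(j,k)\in\Pi}d_{jk}\zeta_{jk}\Bigl(\frac x{\sqrt\tau}\Bigr).
\end{equation}
For $r\ge\sqrt\tau$ this function is $O(r^p|\log\tau|)$, and it vanishes for $r\ge2\tau^{1/4}$.
For $r\le\sqrt\tau$ it is estimated as in Lemma \ref{order-lem}.
The same applies to its derivatives, so for every $k\ge0$
\begin{equation}\label{datasmall}
 \sup r^{k-1}|\nabla^ku_0|\to0\qquad\text{as }\tau\to0 .
\end{equation}
Let $M_t$ be the smooth flow starting from $M_{-\tau}$.

\begin{df}
The flow is \emph{admissible} up to $\bar t\in[-\tau,0)$ if it exists on $[-\tau,\bar t]$
and there is a function $\lambda(t)>0$ for which the following conditions hold on this interval.
\begin{enumerate}
\item[(A1)] $M_t$ is the graph of a function $u$ over $\hat S_{\lambda(t)}$, with $u(\lambda(t)\xi_0)=0$ and $\sup[u]\le\eps_0$.
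\item[(A2)] $\bigl|\log(\lambda(t')/\lambda(t))-\omega\log(t'/t)\bigr|\le\eps$ whenever $t\le t'\le t/e$.
\item[(A3)] $\Gamma(e^{-\eps}\lambda(t),-K/|t|)\le M_t\le\Gamma(e^{\eps}\lambda(t),K/|t|)$ on $B_{2R\sqrt{|t|}}$.
\end{enumerate}
It is \emph{strictly admissible} if $|d|<\eps$ and the bounds in (A1)--(A3) are strict.
\end{df}

Condition (A1) determines $\lambda(t)$.
Indeed $(1-\eps_0)\lambda\le{\rm dist}(0,M_t)\le\lambda$,
and the normal segment through $\lambda\xi_0$ meets $M_t$ exactly once.
This intersection is transversal, so $\lambda(t)$ depends continuously on $M_t$.
Since $T(\xi_0)=0$, we have $\lambda(-\tau)=\lambda_0$.

Where $r\gg\lambda(t)$, an admissible flow is a graph over $\hat\C$, and we denote its height by $v$.
Put
\[
 b(t)=\frac{\lambda(t)}{\sqrt{|t|}},\qquad
 \tilde v(y,t)=\frac{v(\sqrt{|t|}\,y,t)}{\sqrt{|t|}},\qquad
 \chi_t(y)=\chi(|t|^\theta|y|)-\chi(|t|^{-\theta}|y|),
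\]
\[
 P_{jk}(t)=\frac{(\chi_t\tilde v(\cdot,t),\phi_{jk})_\rho}{a(b(t))\,\|\phi_{jk}\|_\rho^2}.
\]
Let $P(d,t)$ be the vector with components $P_{jk}(t)$, $(j,k)\in\Pi$, together with $P_*(t)-1$ in Case II.
It has the same number of components as $d$.
We call the flow \emph{balanced} at $\bar t$ if it is admissible up to $\bar t$ and $P(d,\bar t)=0$.

\subsection{Fixed point argument}

The main a priori estimate is the following. It is proved in Section \ref{Long-sec}.

\begin{pro}\label{Main-pro}
Consider a sequence of flows with initial times $-\tau_i$ and parameters $d^i$, balanced at times $\bar t_i$.
Let $t_i^*\in[-\tau_i,\bar t_i]$ tend to $0$.
Rescale the flows parabolically so that $t_i^*$ becomes $-1$.
Denote the rescaled objects by $M^i_t$, $\lambda_i$, $v_i$, and the rescaled time interval by $I_i$.
Put $b_i=\lambda_i(-1)$ and $q_i=(\lambda_i/b_i)^\alpha$.
Then the following hold along a subsequence.
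\begin{enumerate}
\item[\rm(a)] $v_i(\cdot,-1)/a(b_i)\to\phi_*$ locally smoothly on $\C$.
\item[\rm(b)] $q_i(t)-|t|^\ell\to0$ uniformly on $I_i\cap[-1,-1/e]$.
\item[\rm(c)] For each small $\eta>0$ there is $r_1>0$ such that, for large $i$,
\[
 \Gamma_{b_i}[1-\eta,-\ell-\eta]<M^i_{-1}<\Gamma_{b_i}[1+\eta,-\ell+\eta]\qquad\text{on }B_{r_1}.
\]
\item[\rm(d)] If $t_i^*=-\tau_i$ for all $i$, then $d^i\to0$.
\end{enumerate}
\end{pro}

\begin{lem}\label{strict-lem}
If $\tau$ is small enough, every balanced flow is strictly admissible.
\end{lem}

\begin{proof}
The bound in (A1) is strict by Lemma \ref{reg-lem} below.
Suppose that one of the other bounds fails to be strict for a sequence $\tau_i\to0$.
We apply Proposition \ref{Main-pro} at the time of failure.
Statement (d) excludes $|d^i|=\eps$, and (b) excludes equality in (A2).
After rescaling, the two hypersurfaces in (A3) are
$\Gamma_{b_i}[e^{\pm\alpha\eps},\pm\alpha e^{\pm\alpha\eps}K]$,
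and $\alpha e^{-\alpha\eps}K>\max_{r\le2R}|F_*|\ge\ell$.
So (A3) is strict on $B_{r_1}$ by (c) and Lemma \ref{order-lem}(b).
It is strict for $r_1\le r\le2R$ by (a) and Lemma \ref{order-lem}(a).
\end{proof}

\begin{lem}\label{degree-lem}
If $\tau$ is small enough, then for every $\bar t\in[-\tau,0)$ there is a parameter $d$ whose flow is balanced at $\bar t$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the set of $(d,t)$, $t\le\bar t$, for which the flow is admissible up to $t$.
Let $\mathcal U\subset\mathcal F$ be the set on which it is strictly admissible.
By (A1) and (A2), the flows in $\mathcal F$ have uniformly bounded curvature.
Hence, by smooth dependence on the initial data, $\mathcal F$ is compact, $P$ is continuous on $\mathcal F$,
and $\mathcal U$ is relatively open in $\{(d,t);\ -\tau\le t\le\bar t\}$.
By Lemma \ref{strict-lem}, $P$ has no zero on the relative boundary of $\mathcal U$.
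Therefore $\deg(P(\cdot,t),\mathcal U_t,0)$ is independent of $t$,
where $\mathcal U_t$ is the slice of $\mathcal U$ at $t$ (Theorem 2.2.4 in \cite{Lloyd}).

As $\tau\to0$, we have locally smoothly on $\C$ and uniformly in $d$
\begin{equation}\label{initial}
 \tilde v(\cdot,-\tau)/a(b(-\tau))\to(1+d_*)\phi_*+\sum_{(j,k)\in\Pi}d_{jk}\zeta_{jk}.
\end{equation}
Since $\eps$ is small, \eqref{datasmall}, \eqref{initial}, Lemma \ref{order-lem} and the choice of $K$ show that
$\mathcal U_{-\tau}=\{|d|<\eps\}$.
By \eqref{initial} and dominated convergence (see Lemma \ref{ext-lem}), $P(d,-\tau)\to d$ uniformly.
So the degree is one.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{1-thm}]
Fix a small $\tau$ and let $\bar t_m\to0$.
Choose $d^m$ whose flow is balanced at $\bar t_m$, and pass to a subsequence so that $d^m\to d$.
The flow with parameter $d$ is admissible up to every negative time.
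On compact subsets of $[-\tau,0)$ it is a smooth limit of balanced flows.
By a diagonal argument, it satisfies Proposition \ref{Main-pro}(a)--(c) for every sequence $t_i^*\to0$.

Statement (b) gives $\lambda(t/e)/\lambda(t)\to e^{-\omega}$, and hence $\lambda(t)=|t|^{\omega+o(1)}$.
By (A1), we have $|A|\le c/r\le c/\lambda(t)$, and the area of $M_t\cap B_s$ is at most $cs^n$.
Together with (a) and $a(b(t))\to0$, this proves (ii).
Statement (c) and the derivative bounds \eqref{Ck} below give $M_t/\lambda(t)\to S$ locally smoothly.
Since $S$ is not flat, (i) and (iii) follow.
\end{proof}

\subsection{Fundamental estimates}

The following estimates hold for all admissible flows, with constants independent of $\tau$, $d$ and $\bar t$.
By (A1), $|A|\le c/r$.
The local derivative estimates of \cite{EH}, together with \eqref{datasmall} near the initial time,
give $|\nabla^kA|\le c_kr^{-1-k}$. Therefore
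\begin{equation}\label{Ck}
 |\nabla^ku|\le c_kr^{1-k},\qquad|\nabla^kv|\le c_kr^{1-k},
\end{equation}
and these constants do not depend on $\eps$.
In particular, the coefficients of \eqref{linear} have scale invariant bounds of all orders.

Define the amplitude
\[
 \mu(t)=|t|^{(1-p)/2}a(b(t))=c_*\bigl(\lambda(t)/|t|^\omega\bigr)^\alpha|\log b(t)|^\iota .
\]
Iterating (A2), we find that its left side is at most $\eps(1+|\log(t'/t)|)$ for all $t,t'$. Hence
\begin{equation}\label{slow}
 b(t)\le c|t|^{(2\omega-1)/4},\qquad
 \mu(t')\le ce^{2\alpha\eps|\log(t'/t)|}\mu(t),\qquad
 \mu(t)\ge c^{-1}|t|^{2\alpha\eps}.
\end{equation}
Finally, $h_b+T_b\le c\,a(b)r^{-\beta}$ for $b^{1/2}\le r\le R$.
So (A3) and \eqref{height} give
\begin{equation}\label{inner}
 |\tilde v|\le c\,a(b(t))|y|^{-\beta}\qquad\text{for }b(t)^{1/2}\le|y|\le R .
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
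\section{Exterior estimates}\label{Ext-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section the flow is assumed to be admissible.

\begin{lem}\label{ext-lem}
For $b(t)^{1/2}\le|y|\le|t|^{-1/2}$,
\[
 |\tilde v(y,t)|\le c\,a(b(t))\bigl(|y|^{-\beta}+|y|^{p+1}\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{inner}, we may assume $|y|\ge R$.
Fix a time $t^*$ and put $m=\mu(t^*)|t^*|^{-1/2}$.
By \eqref{slow}, $m\ge c^{-1}$, and $\mu(t)|t|^{-1/2}\le cm$ for $t\le t^*$.
Consider the region
\[
 R\sqrt{|t|}\le r\le1,\qquad-\tau\le t\le t^* .
\]
On its parabolic boundary we have $|v|\le cmr^{p+1}$.
This follows from \eqref{inner} at $r=R\sqrt{|t|}$, from (A1) at $r=1$,
and from $|v|\le c\mu(-\tau)r^p(1+\log(r/\sqrt\tau))$ at $t=-\tau$.
Comparison with $cm\psi$ in \eqref{linear} gives $|v(\cdot,t^*)|\le cmr^{p+1}$, which is the claim.
\end{proof}

In both cases $\beta+g_j<n$ for every $j$.
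So the bound in Lemma \ref{ext-lem} is integrable against each $\phi_{jk}\rho$,
and dominated convergence applies to the integrals $P_{jk}$.

\begin{lem}\label{reg-lem}
The height $u$ in {\rm(A1)} satisfies $\sup[u]<\eps_0$.
\end{lem}

\begin{proof}
In this proof $c$ is independent of $\eps$, and $\tau_0$ is small depending on $\eps$.
For $r\le\sqrt{|t|}$, (A3) and Lemma \ref{order-lem}(a) give $|u|\le c\eps r$.
For $|t|\le r^2\le|t|/\eps$, Lemma \ref{ext-lem} gives $|v|\le\eps r$.
For $r^2\ge|t|/\eps$, put $t'=\max\{-\tau,-\eps r^2\}\le t$.
Then $|v(x,t')|\le\eps r$, by the previous case or by \eqref{datasmall}.
Since $|A|\le c/r$, we have $|v_t|\le c/r$, and so $|v(x,t)|\le c\eps r$.
For $r\ge\sqrt{|t|}$, the height of $\hat S_{\lambda(t)}$ over $\hat\C$ is also at most $\eps r$.
Thus $|u|\le c\eps r$ everywhere.
Interpolation with \eqref{Ck} yields $[u]\le c\eps^{1/3}<\eps_0$.
\end{proof}

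A compactness argument cannot exclude a slow drift of the resonant modes.
For them we need an estimate which gains a power of $|t|$.

\begin{lem}\label{res-lem}
There are $\theta,\delta>0$, independent of $\eps$, with the following property.
Let $(j,k)\in\Pi$ be resonant, or let $(j,k)=*$ and $\beta<(n-2)/2$. Then
\begin{equation}\label{res}
 \Bigl|t\frac d{dt}(\mu P_{jk})\Bigr|\le c\,\mu(t)|t|^\delta .
\end{equation}
If the flow is balanced at $\bar t$, then $|P_{jk}(t)|\le c|t|^\delta$ on $[-\tau,\bar t]$ for every resonant $(j,k)\in\Pi$.
\end{lem}

\begin{proof}
For small $\theta$, Lemma \ref{ext-lem} applies on a neighborhood of the support of $\chi_t$, by \eqref{slow}.
Put $\hat\chi=\chi_t(x/\sqrt{|t|})$.
Since $p_{jk}=p$, we have $\mu P_{jk}=\int_\C\hat\chi v\Theta_{jk}$. Hence
\[
 \frac d{dt}(\mu P_{jk})=\int_\C v\,(\pa_t+L_\C)(\hat\chi\Theta_{jk})+\int_\C\hat\chi\Theta_{jk}\,(v_t-L_\C v).
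\]
We multiply by $|t|/\mu$ and estimate each part.
The first integrand is supported where $\hat\chi$ is not locally constant.
By Lemma \ref{ext-lem}, the inner annulus contributes $O(|t|^{\theta(n-2-\beta-g_j)})$.
This exponent is positive for the indices under consideration.
The outer annulus contributes $O(|t|)$, because of the Gaussian factor.

For the second integral, interpolation between Lemma \ref{ext-lem} and \eqref{Ck} gives
$[\tilde v]\le c\,a(b)^{3/4}|t|^{-c'\theta}$ on the support of $\chi_t$.
Here and below $c'$ depends only on $\C$ and $\ell$.
By \eqref{graph}, this integral contributes $O(a(b)^{1/2}|t|^{-c'\theta})$.
By \eqref{slow}, this is bounded by a positive power of $|t|$ if $\theta$ is small.
So \eqref{res} holds.

For the last statement, integrate \eqref{res} from $t$ to $\bar t$, where $P_{jk}$ vanishes,
and use \eqref{slow} with $2\alpha\eps<\delta$.
\end{proof}

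%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Inner estimates}\label{Inn-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, we work with the rescaled sequence of Proposition \ref{Main-pro}
and pass to subsequences freely.
By \eqref{slow}, $b_i\to0$.
Write $\Gamma_i=\Gamma_{b_i}$ and $I_i=[t_i^-,t_i^+]$.
We may assume that $d^i\to d$ and $t_i^\pm\to t^\pm$, where $-\infty\le t^-\le-1\le t^+\le0$.
Put $I=[t^-,t^+]\cap(-\infty,0)$, which may be a single point.
If $t^-$ is finite, then $\tau_i\to0$.
By (A2),
\begin{equation}\label{qbound}
 \bigl|\log(q_i(t)/|t|^\ell)\bigr|\le\alpha\eps(1+|\log|t||).
\end{equation}

The functions $V_i=v_i/a(b_i)$ are locally bounded by Lemma \ref{ext-lem}.
The Schauder estimates for \eqref{linear} bound all their derivatives locally.
By \eqref{initial}, these bounds hold up to the initial time.
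So there is a smooth function $V=\sigma w$ on $\C\times I$ such that
$V_i(\cdot,t_i)\to V(\cdot,t)$ locally smoothly whenever $t_i\in I_i$ and $t_i\to t\in I$.
By \eqref{graph}, $V_t=L_\C V$.
By (A3), Lemma \ref{order-lem}(a), Lemma \ref{ext-lem} and \eqref{qbound},
\begin{equation}\label{Vbound}
 |V(\sqrt{|t|}\,y,t)|\le c|t|^{p/2}e^{\alpha\eps|\log|t||}\bigl(|y|^{-\gamma}+|y|^{p+1}\bigr).
\end{equation}
Moreover, for $t$ in a compact subset of $(-\infty,0)$,
(A3) and Lemma \ref{order-lem}(b) give a constant $\Lambda$ such that, for large $i$,
\begin{equation}\label{coarse}
 \Gamma_i[1/\Lambda,-\Lambda]<M^i_t<\Gamma_i[\Lambda,\Lambda]\qquad\text{on }B_{\sqrt{|t|}} .
\end{equation}
In Case I this shows that $w$ has a positive lower bound near $r=0$.

\subsection{Barriers}

\begin{lem}\label{comp-lem}
Let $[t_i',t_i'']\subset I_i$ converge to $[t',t'']\subset I$.
Let $Q>0$ and $F_0$ be smooth functions of $t$ on a neighborhood of $[t',t'']$, with $Q'>F_0$.
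There is $B\ge1$, depending only on bounds for $Q$, $1/Q$, $Q'$, $F_0$, $F_0'$, with the following property.
Put $F=F_0-Br^2$ and let $0<r_1\le B^{-1/2}$.
Suppose that $w<w[Q,F]$ on $\{r=r_1\}\times[t',t'']$, and that
\begin{equation}\label{below}
 M^i_t<\Gamma_i[Q,F]\qquad\text{on }B_{r_1}
\end{equation}
holds at $t=t_i'$ for large $i$.
Then \eqref{below} holds for all $t\in[t_i',t_i'']$ if $i$ is large.

The same is true with both comparisons reversed, if $Q'<F_0$ and $F=F_0+Br^2$.
\end{lem}

\begin{proof}
Put $\lambda=b_iQ^{1/\alpha}$ and $\bar T=|T|+J$.
The hypersurface $\Gamma_i[Q,F]$ is parametrized by
\[
 \lambda(\xi+z\nu),\qquad z=\frac{\lambda^2}{\alpha Q}\bigl(F_0-B\lambda^2|\xi|^2\bigr)T,\qquad\xi\in S,\quad\lambda|\xi|\le2r_1 .
\]
Since $B\lambda^2|\xi|^2\le4$, we have $|\xi|[z]+|z_t|\le c\lambda^2\bar T$, with $c$ independent of $B$.
The normal of this hypersurface is $\nu+O(|\nabla z|)$, so its normal speed is
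\[
 \frac{Q'}{\alpha Q}\lambda J+O(\lambda^3\bar T).
\]
The quadratic term in its mean curvature is $O(\lambda^3\bar T^2|\xi|^{-3})$, and $\bar T\le c|\xi|^3$.
So its mean curvature is
\[
 \frac{F_0}{\alpha Q}\lambda J-\frac B{\alpha Q}\lambda^3L_S(|\xi|^2T)+O(\lambda^3\bar T).
\]
Since $S$ is minimal,
\[
 L_S(|\xi|^2T)=|\xi|^2J+2nT+4\xi\cdot\nabla T .
\]
At infinity the last two terms add up to $(2n+12-4\alpha+o(1))T$.
The number $2n+12-4\alpha$ equals $2D+8$ in Case I and $2D\ge8$ in Case II.
As $J=o(T)$, it follows that $L_S(|\xi|^2T)\ge\bar T-cJ$ on all of $S$.
Thus the speed exceeds the mean curvature by at least
\[
 \frac{Q'-F_0-cB\lambda^2}{\alpha Q}\,\lambda J+\Bigl(\frac B{\alpha Q}-c\Bigr)\lambda^3\bar T .
\]
This is positive if we first take $B$ large and then $i$ large.

By Lemma \ref{order-lem}(a) and the hypothesis at $r=r_1$,
the two hypersurfaces remain strictly ordered on $\pa B_{r_1}$.
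So at a first time when \eqref{below} fails, $M^i_t$ touches $\Gamma_i[Q,F]$ from below at an interior point.
There the speed of $\Gamma_i[Q,F]$ is at most that of $M^i_t$.
The latter equals the mean curvature of $M^i_t$, which is at most that of $\Gamma_i[Q,F]$.
This is a contradiction.
Reversing the signs gives the last statement.
\end{proof}

\begin{lem}\label{cusp-lem}
If $D<2$, then $w$ has no cusp.
\end{lem}

\begin{proof}
We are in Case I.
Suppose that there is a cusp at $t''$, with $w\le g(t)-cr^{2-D}$ for small $r$ and $|t-t''|\le s$.
By \eqref{coarse}, $g(t'')>0$, so we may assume $g>0$ on this time interval.
Choose $m>0$ such that $g(t''-s)e^{ms^2}>2\Lambda$, and put
\[
 Q=g(t)e^{m(t-t'')^2}-r_1^2,\qquad F_0=Q'-1 .
\]
The constant $B$ of Lemma \ref{comp-lem} is uniform for small $r_1$.
Hence $w[Q,F]\ge g-c'r_1^2$ at $r=r_1$, with $c'$ independent of $r_1$.
Since $2-D<2$, the hypothesis at $r=r_1$ holds for small $r_1$.
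The ordering at time $t''-s$ follows from \eqref{coarse} and Lemma \ref{order-lem}(b).
Lemma \ref{comp-lem} now gives $w\le w[Q,F]$ for $r<r_1$ and $|t-t''|\le s$.
Along the sequence in the definition of a cusp, this yields $g(t'')\le g(t'')-r_1^2$, which is absurd.
For the other sign, use $Q=g(t)e^{-m(t-t'')^2}+r_1^2$ with large $m$, and $F_0=Q'+1$.
\end{proof}

\subsection{The tip in Case II}

In Case II the barriers transport the gap in (A3) but do not reduce it.
The next lemma removes this gap.

\begin{lem}\label{osc-lem}
Assume Case II, $t^-=-\infty$, and $q_i(-2)\to q$.
For each $\eta\in(0,q)$ there is $\Lambda_\eta$ such that, for large $i$,
\[
 \Gamma_i[q-\eta,-\Lambda_\eta]<M^i_{-2}<\Gamma_i[q+\eta,\Lambda_\eta]\qquad\text{on }B_1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: the equation for the leaf parameter.}
By Lemma \ref{T-lem}, $T/h=(1+o(1))k(r)$,
where $k(r)=c\,r^{\gamma^+-\gamma^-}(\log r)^\iota$ and $k(r)/r^2\to\infty$.
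Put $l_i=\lambda_i(-2)$, and define $N_i$ by $l_i^2k(N_i)=\eps'$ with a small fixed $\eps'>0$.
Then $N_i\to\infty$ and $l_iN_i\to0$.
Consider the flows
\[
 \tilde M^i_s=l_i^{-1}M^i_{-2+l_i^2s},\qquad-4N_i^2\le s\le0 .
\]
If $\eps'$ is small, (A2), (A3) and Lemma \ref{order-lem}(a) show that
they lie between $e^{-4\eps}S$ and $e^{4\eps}S$ on $B_{3N_i}$.
There they are graphs over $S$ with height $|u|\le cJ$.
Interior estimates for \eqref{linear} give $r^k|\nabla^ku|\le c_kJ$ on $(S\cap B_{N_i})\times[-N_i^2,0]$.

For $\vartheta$ near $1$, let $\Phi(\cdot,\vartheta)$ be the height of the leaf $\vartheta^{1/(1+\beta)}S$ over $S$.
Then $\Phi_\vartheta>0$.
By Lemma \ref{HS-lem},
\[
 \Phi=(\vartheta-1)c_1r^{-\beta}e_1+O_*(r^{-\beta-\delta_0}),
\]
where we may assume $\delta_0<1$, and this expansion can be differentiated in $\vartheta$.
Define $\vartheta_i(\xi,s)$ by $u=\Phi(\xi,\vartheta_i)$.
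Then $|\vartheta_i-1|\le1/2$, $r^k|\nabla^k\vartheta_i|\le c_k$ and $\vartheta_i(\xi_0,0)=1$.
Moreover
\[
 \nabla u=\nabla\Phi+\Phi_\vartheta\nabla\vartheta_i,
\]
\[
 \nabla^2u=\nabla^2\Phi+\Phi_\vartheta\nabla^2\vartheta_i
 +\nabla\Phi_\vartheta\otimes\nabla\vartheta_i+\nabla\vartheta_i\otimes\nabla\Phi_\vartheta
 +\Phi_{\vartheta\vartheta}\nabla\vartheta_i\otimes\nabla\vartheta_i .
\]
Every leaf is stationary, so $\mathcal M(\xi,\Phi,\nabla\Phi,\nabla^2\Phi)=0$.
We subtract this from \eqref{graph} and divide by $\Phi_\vartheta$.
Since $\Phi_{\vartheta\vartheta}/\Phi_\vartheta\to0$ and $J/r\to0$ at infinity, we obtain
\[
 \pa_s\vartheta_i=\mathcal L_i\vartheta_i,\qquad
 \mathcal L_i=(g_S^{kl}+o(1))\nabla_{kl}+\bigl(2\nabla\log J+o(r^{-1})\bigr)\cdot\nabla .
\]
The errors are understood as $r\to\infty$, uniformly in $i$ and $s$.
The operators $\mathcal L_i$ are uniformly elliptic and have no term of order zero.
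Their coefficients are locally bounded with all derivatives.

\emph{Step 2: doubling the variables.}
Put $G=r^2\log(1+r)$.
Since $2\beta\ge n$,
\[
 \mathcal L_iG=(2(n-2\beta)+o(1))\log r\le o(\log r).
\]
On $S\times S$, let $\hat{\mathcal L}_i$ be the sum of the operators $\mathcal L_i$ acting in each variable, and put
\[
 \varrho=\max\{|\xi|,|\xi'|\},\qquad\mathcal G=(G(\xi)+G(\xi'))^{1/2}.
\]
There is $\varrho_0$, independent of $i$, such that for $\varrho\ge\varrho_0$
\[
 \hat{\mathcal L}_i\mathcal G\le\frac{o(\log\varrho)}{\mathcal G}-c\,\frac{\varrho^2\log^2\varrho}{\mathcal G^3}
 \le-c\,\frac{\sqrt{\log\varrho}}\varrho .
\]
Consider
\[
 Z_i=(1+s/N_i^2)\bigl(\vartheta_i(\xi,s)-\vartheta_i(\xi',s)\bigr),\qquad\varrho\le N_i,\quad-N_i^2\le s\le0 .
\]
It satisfies $|Z_i|\le1$ and $(\pa_s-\hat{\mathcal L}_i)Z_i\le N_i^{-2}$, and it vanishes at $s=-N_i^2$.
Let $m_i\ge0$ be its maximum over $\{\varrho\le\varrho_0\}$ and all $s$.
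We compare $Z_i$ with $m_i+c\,\mathcal G/(N_i\sqrt{\log N_i})$ on $\{\varrho_0\le\varrho\le N_i\}$, with $c$ large.
This gives
\begin{equation}\label{Z}
 Z_i\le m_i+c\varrho/N_i .
\end{equation}

We claim that $m_i\to0$.
Otherwise $m_i\to m>0$ along a subsequence.
Let $m_i$ be attained at time $s_i$.
Then $1+s_i/N_i^2\ge m_i$, so $s_i+N_i^2\to\infty$.
Translate $s_i$ to $0$ and pass to a limit.
We obtain a solution $Z$ of a parabolic equation without term of order zero on $S\times S\times(-\infty,0]$.
By \eqref{Z}, $Z\le m$, with equality at some point at time $0$.
The strong maximum principle gives $Z\equiv m$.
But $Z$ vanishes on the diagonal, so the claim holds.

\emph{Step 3: conclusion.}
By \eqref{Z}, $|\vartheta_i(\xi,0)-1|\le o(1)+c|\xi|/N_i$.
So for a small $\eta'>0$, the hypersurface $M^i_{-2}$ lies between the leaves $\Gamma_i[q\pm\eta/2,0]$ on $B_{\eta'l_iN_i}$.
On this ball the assertion follows from Lemma \ref{order-lem}(b), for any $\Lambda_\eta>0$.
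For $\eta'l_iN_i/2\le r\le1$, the definition of $N_i$ gives $h_{b_i}\le c(\eta')T_{b_i}$.
There (A3) and \eqref{height} give $|v_i|\le c(\eta')T_{b_i}$.
Using \eqref{height} again, we obtain the assertion for large $\Lambda_\eta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Long time estimates}\label{Long-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Proposition \ref{Main-pro}.
If $t^-$ is finite, we may assume that $q_i(t_i^-)\to q^->0$.

\subsection{The outer profile}

By Lemmas \ref{rep-lem} and \ref{cusp-lem}, the coefficients $C_{jk}$ of $V$ are constant on $I$.
Let $P^i_{jk}(t)$ denote $P_{jk}$ for the $i$-th flow at the rescaled time $t$.
If $t_i\in I_i$ and $t_i\to t\in I$, dominated convergence gives
\begin{equation}\label{PC}
 q_i(t_i)P^i_{jk}(t_i)\to|t|^{\ell+(p_{jk}-p)/2}C_{jk}.
\end{equation}

\begin{lem}\label{outer-lem}
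We have $V=C_*U_*$.
If $t^-$ is finite, then $d_{jk}=0$ for all $(j,k)\in\Pi$, and $C_*=(1+d_*)q^-|t^-|^{-\ell}$.
\end{lem}

\begin{proof}
By \eqref{Vbound},
\begin{equation}\label{Cbound}
 |C_{jk}|\le c_{jk}|t|^{(p-p_{jk})/2}e^{\alpha\eps|\log|t||}\qquad\text{for all }t\in I .
\end{equation}
We first show that $C_{jk}=0$ for $(j,k)\in\Pi$.
If $t^+<0$, this follows from \eqref{PC} at $t_i=t_i^+$, since the flows are balanced.
If $t^+=0$ and $p_{jk}<p$, let $t\to0$ in \eqref{Cbound}.
If $p_{jk}=p$, use \eqref{PC} at $t_i=-1$, together with Lemma \ref{res-lem} and $t_i^*\to0$.

If $t^-=-\infty$, letting $t\to-\infty$ in \eqref{Cbound} shows that $C_{jk}=0$ for $p_{jk}>p$ as well.
Hence $V=C_*U_*$.
If $t^-$ is finite, \eqref{initial} gives
\[
 V(\sqrt{|t^-|}\,y,t^-)=q^-|t^-|^{p/2-\ell}\Bigl((1+d_*)\phi_*+\sum_{(j,k)\in\Pi}d_{jk}\zeta_{jk}\Bigr)(y).
\]
By the first part and the choice of $\zeta_{jk}$, all $d_{jk}$ vanish.
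So $V$ is the stated multiple of $U_*$ at time $t^-$, and therefore on all of $I$.
\end{proof}

\subsection{The matching law}

If $t^-$ is finite, put $t'=t^-$, $t_i'=t_i^-$ and $I'=I$.
Otherwise put $t'=t_i'=-2$ and $I'=I\cap(-2,0)$.
Define
\[
 g(t)=C_*|t|^\ell+C',
\]
where $C'=0$ in Case I, and $C'$ is determined by $g(t')=\lim q_i(t_i')$ in Case II.
By Lemma \ref{outer-lem}, $w=C_*W$ is a polynomial in $(r^2,t)$, and
\[
 w(0,t)=g(t)\quad\text{in Case I},\qquad w(0,t)=g'(t)\quad\text{in Case II}.
\]
If $t^-$ is finite, then $g(t^-)=q^-$ in both cases.
Moreover, by \eqref{data}, $M^i_{t_i^-}$ then coincides on a fixed ball about the origin with $\Gamma_i[q_i(t_i^-),F_i]$,
where $F_i\to F^-$ and $w[q^-,F^-]=w(\cdot,t^-)$.

\begin{lem}\label{match-lem}
The function $g$ is positive on $I'$.
Let $t_i\in I_i$ and $t_i\to t\in I'$.
For each small $\eta>0$ there is $r_1>0$ such that, for large $i$,
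\begin{equation}\label{fine}
 \Gamma_i[g(t)-\eta,g'(t)-\eta]<M^i_{t_i}<\Gamma_i[g(t)+\eta,g'(t)+\eta]\qquad\text{on }B_{r_1}.
\end{equation}
In particular $q_i(t_i)\to g(t)$.
\end{lem}

\begin{proof}
The last statement follows from \eqref{fine}, because $\lambda_i(t_i)\xi_0\in M^i_{t_i}$.
To prove \eqref{fine} we apply Lemma \ref{comp-lem} on $[t_i',t_i]$.

\emph{Case I.}
Here $g>0$ by \eqref{coarse}.
Choose a smooth $Q>g$ with $Q(t)<g(t)+\eta$.
If $t^-=-\infty$, we also require $Q(-2)>\Lambda$, which is possible since $t>-2$.
Put $F_0=Q'-1$.
For small $r_1$, the hypothesis at $r=r_1$ holds because $Q>w(0,\cdot)$.
The ordering at $t_i'$ follows from Lemma \ref{order-lem}(b),
applied to the initial data if $t^-$ is finite, and to \eqref{coarse} otherwise.
Lemma \ref{comp-lem} and Lemma \ref{order-lem}(b) give the upper bound in \eqref{fine}.
For the lower bound, take $0<Q<g$ with $Q(t)>g(t)-\eta$ and $F_0=Q'+1$,
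and require $Q(-2)<1/\Lambda$ if $t^-=-\infty$.

\emph{Case II.}
Assume for the moment that $g>0$ on $[t',t]$, and let $\eta<\min_{[t',t]}g$.
Choose smooth $Q$ and $F_0$ with
\[
 Q'>F_0>g',\qquad Q(t')=g(t')+\eta/2,\qquad Q(t)<g(t)+\eta,\qquad F_0(t)<g'(t)+\eta .
\]
If $t^-=-\infty$, we also require $F_0(-2)>\Lambda_{\eta/4}+1$, with the constant of Lemma \ref{osc-lem}.
This is possible, since $F_0-g'$ can be large at $-2$ and still have a small integral.
For small $r_1$, the hypothesis at $r=r_1$ holds because $F_0>w(0,\cdot)$.
The ordering at $t_i'$ follows from Lemma \ref{order-lem}(b),
applied to the initial data if $t^-$ is finite, and to Lemma \ref{osc-lem} otherwise.
This gives the upper bound in \eqref{fine}.
For the lower bound we use $2g-Q>0$ and $2g'-F_0$ in place of $Q$ and $F_0$,
with $F_0(-2)$ chosen larger if necessary.

Thus $q_i\to g$ as long as $g$ stays positive.
Since $g(t')>0$, and $q_i$ has a locally uniform positive lower bound by \eqref{qbound},
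$g$ cannot reach zero in $I'$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Main-pro}]
We claim that $C'=0$ also in Case II.
If $t^+=0$, then \eqref{qbound} and Lemma \ref{match-lem} give $g(t)\to0$ as $t\to0$, and the claim follows.
If $t^+<0$, then $P^i_*(t_i^+)=1$ because the flows are balanced.
So \eqref{PC} gives $g(t^+)=C_*|t^+|^\ell$, and again $C'=0$.

Since $q_i(-1)=1$, we have $C_*=g(-1)=1$ in both cases.
Hence $V=U_*$ and $g(t)=|t|^\ell$.
Statement (a) follows at once, and (b) and (c) follow from Lemma \ref{match-lem}.
In the situation of (d), we have $t^-=-1$ and $q^-=1$.
Lemma \ref{outer-lem} then gives $d_{jk}=0$ and $1+d_*=C_*=1$, so that $d=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Mean curvature estimates}\label{H-sec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[\bf Proof of Theorem \ref{2-thm}]
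We are in Case I, with $\gamma=\beta=\gamma^-<\gamma^+$ and $\iota=0$.
Proposition \ref{Main-pro}(a) and dominated convergence give $P_*(t)\to1$.
By \eqref{res}, $\log(\mu P_*)$ therefore has a finite limit as $t\to0$.
Since $\mu=c_*(\lambda/|t|^\omega)^\alpha$, we get $\lambda(t)/|t|^\omega\to c_0\in(0,\infty)$.

Now let $\ell>\alpha$, so that $\omega>1$ and $p>2$.
Since $\mu$ is bounded, Lemma \ref{ext-lem} gives $|v|\le cr^p$ wherever $r$ is comparable to $\sqrt{|t|}$.
We repeat its proof with the supersolution $r^p+\frac12R_1^2t\,r^{p-2}$, where $R_1$ is large.
It follows that $|v|\le cr^p$ for $r_1\sqrt{|t|}\le r\le1$, for any fixed $r_1>0$.
Interior estimates for \eqref{linear} then give
\begin{equation}\label{Hout}
 |H|\le cr^{p-2}\qquad\text{for }r_1\sqrt{|t|}\le r\le1/2 .
\end{equation}
For $r\ge1/2$, the mean curvature is bounded by Theorem \ref{1-thm}(i).

It remains to treat $r\le r_1\sqrt{|t|}$.
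Since $\ell-1-\omega\gamma=\omega-1>0$, we can choose $s\in(\gamma^-,\gamma^+)$ with $\ell-1>\omega s$.
By (F1) in the Appendix, there is $f=O_*(r^{-s})$ with $L_Sf=-r^{\gamma-s-2}J$.
The maximum principle for $f/J$ gives $f>0$.
Then $\Delta_Sf\le-cr^{-s-2}$, and comparison on balls of radius comparable to $r$ gives $f\ge cr^{-s}$.
Extend $f$ so that it is constant along the normals of $S$.
Put $l(t)=c_0|t|^\omega$ and
\[
 \Psi(x,t)=|t|^{\ell-1}l(t)^{-s}f(x/l(t)).
\]
On $M_t\cap B_{\sqrt{|t|}}$ this function is comparable to $|t|^{\ell-1}r^{-s}$.

Let $u$ be the height of $M_t$ over $l(t)S$.
By Theorem \ref{1-thm}(iii), (A3) and \eqref{Ck}, $[u]\to0$ uniformly on $B_{\sqrt{|t|}}$.
Hence, along the flow,
\[
 \Bigl(\frac d{dt}-\Delta_{M_t}-|A|^2\Bigr)\Psi
 =\Psi_t-{\rm tr}_{M_t}\nabla^2\Psi-|A|^2\Psi
 \ge\Bigl(\frac{c^{-1}-o(1)}{r^2}-\frac c{|t|}\Bigr)\Psi .
\]
This is positive for $r\le r_1\sqrt{|t|}$ if $r_1$ and $|t|$ are small.
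The same operator annihilates $H$.
On $r=r_1\sqrt{|t|}$, \eqref{Hout} gives $|H|\le c|t|^{\ell-1-\gamma/2}\le c\Psi$.
The maximum principle, started at a fixed time close to $0$, yields
\[
 |H|\le c\Psi\le c|t|^{\ell-1-\omega s}\qquad\text{for }r\le r_1\sqrt{|t|} .
\]
The right side is bounded.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

On the end of $S$, the coefficients of $L_S$ differ from those of $L_\C$ by a relative error $O_*(r^{-1})$.
We use the weighted elliptic theory on asymptotically conical manifolds
(\cite{LM}; see \cite{Marshall} for H\"older spaces).
It states that $L_S$ is Fredholm from weight $s$ to weight $s-2$ if $s$ differs from all $-\gamma_j^\pm$,
and that the cokernel consists of the Jacobi fields which are $O(r^{2-n-s})$.
A Jacobi field $z=o(J)$ vanishes, by the maximum principle for $z/J$.
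This gives the first of the following facts.
The second is the expansion at an indicial root from the same theory.
\begin{enumerate}
\item[(F1)] Let $s>2-n+\beta$ differ from all $-\gamma_j^\pm$.
For every smooth $f=O_*(r^{s-2})$, the equation $L_Sz=f$ has a smooth solution $z=O_*(r^s)$.
\item[(F2)] Let $\gamma^-<\gamma^+$ and let $\eta>0$ be small.
If $z=O_*(r^{-\gamma^-+\eta})$ and $L_Sz=O_*(r^{-\gamma^--2-\eta})$,
then $z=k\,r^{-\gamma^-}e_1+O_*(r^{-\gamma^--\eta})$ for some $k\in\R$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{T-lem}]
Write $J=J_0+O_*(r^{-\beta-\delta_0})$, where $J_0=r^{-\beta}(c_1'+c_2'\log r)e_1$ and $\delta_0<1$.
Note that
\[
 L_\C(r^{2-\beta}e_1)=2(n-2\beta)r^{-\beta}e_1 .
\]
We first define an approximate solution $T_0$.
\begin{itemize}
\item If $2\beta<n$, the equation $L_\C T_0=J_0$ has a solution $T_0=r^{2-\beta}(c_1''+c_2''\log r)e_1$
with $T_0/(r^2J_0)\to1/(2D)$.
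\item If $2\beta=n$, it has the solution $T_0=\frac12c_1'r^{-\gamma^-}(\log r)e_1$.
\item If $2\beta>n$, we put $T_0=0$.
\end{itemize}
Cut off $T_0$ so that it is supported in the end of $S$.
In all three cases $f=J-L_ST_0=O_*(r^{1-\alpha-\eta})$ for small $\eta>0$.
We solve $L_Sz=f$ and put $T=T_0+z$.

If $2\beta<n$, we apply (F1) with $s=2-\beta-\eta$.
Then $z$ is of lower order than $T_0$.
If $2\beta\ge n$, then $2-n+\beta=-\gamma^-$.
We apply (F1) with $s=-\gamma^-+\eta$, and then (F2).
For $2\beta=n$, the term $T_0$ still dominates, because of the logarithm.
For $2\beta>n$, Green's formula on $S\cap B_s$ with $s\to\infty$ gives
\[
 \int_SJ^2=\int_S(JL_ST-TL_SJ)=k\,c_1'(\gamma^+-\gamma^-),
\]
so that $k>0$.
The stated asymptotics follow in each case.
Finally we replace $T$ by $T-T(\xi_0)J$.
Since $J(\xi_0)=1$ and $J=o(T)$, this achieves $T(\xi_0)=0$ and preserves the other properties.
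\end{proof}

\end{document}
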